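\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prep}{Prep}

\begin{document}
\title[Non-Archimedean Rigidity in Every Dimension]{Non-Archimedean Rigidity of Green Functions in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
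Let $f$ be a polarized endomorphism of a smooth projective variety, for instance of $\bP^N$, over a non-Archimedean field of residue characteristic $0$. Suppose that its Julia set contains a classical point with Zariski dense backward orbit. We prove that any endomorphism with the same polarization and the same equilibrium measure is tied to $f$ by the Levin--Przytycki relations. In dimension one this is due to Gong--Yap and Ji--Yap.

We also prove that a single germ of the Green function determines the dynamics: an analytic germ that carries one Green function to a multiple of another is a branch of a preperiodic algebraic correspondence. Both results rest on a finiteness theorem for local symmetries of plurisubharmonic functions, which involves no dynamics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\textbf{Standing assumptions.} The field $k$ is algebraically closed and complete for a non-trivial non-Archimedean absolute value, and its residue field has characteristic $0$. Varieties are irreducible and defined over $k$.

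\subsection{Rigidity of equilibrium measures}
Let $X$ be a smooth projective variety of dimension $N\ge1$, and let $L$ be an ample line bundle. An endomorphism $f$ of $X$ is \emph{polarized by $L$}, of degree $d\ge2$, if $f^*L\simeq L^d$. The main example is an endomorphism of $\bP^N$. Such a map has a Green function $G_f$ and an equilibrium measure $\mu_f$ on the Berkovich space $X^{\an}$ \cite{CL06}. We call $\J_f=\supp\mu_f$ the Julia set, and we call the points of $X(k)$ \emph{classical}.

How much of $f$ can be recovered from $\mu_f$? For non-exceptional complex rational maps, Levin \cite{Lev90} and Levin--Przytycki \cite{LP97} showed that $\mu_f=\mu_g$ forces a functional equation between iterates of $f$ and $g$. Theorems of this kind complete many equidistribution arguments in arithmetic dynamics.

Gong and Yap \cite{GY26} found that their non-Archimedean counterparts lead to uniform bounds. They proved rigidity for one-variable polynomials without potential good reduction, and deduced the DeMarco--Krieger--Ye conjecture on common preperiodic points for polynomials. Ji and Yap \cite{JY26} extended rigidity to rational maps with positive Lyapunov exponent and settled the conjecture for all rational maps.

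Both proofs are one-dimensional. The first uses the tree of a polynomial, and the second uses the ergodic theory of Favre and Rivera-Letelier \cite{FRL25} on the Berkovich line. In higher dimension, Y.~Zhang \cite{Zha26} has proved measure rigidity theorems for regular polynomial endomorphisms over $\C$, including the Levin--Przytycki relations for non-special maps of $\C^2$. Gauthier and Taflin \cite{GT26} point out the need for non-Archimedean methods in higher dimension. We know of no earlier non-Archimedean rigidity theorem there.

Our results hold in every dimension, under one hypothesis:
\begin{equation}\label{eq:star}\tag{$\star$}
\text{the classical points of $\J_f$ are Zariski dense in $X$.}
\end{equation}
It suffices that $\J_f$ contain one classical point with Zariski dense backward orbit, or one repelling classical periodic point (Lemma \ref{lem:criterion}). No expansion or regularity is assumed on the rest of $\J_f$.

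\begin{theorem}\label{thm:global}
Let $f,g$ be endomorphisms of $X$ polarized by $L$, and assume that $f$ satisfies \eqref{eq:star}. The following are equivalent.
\begin{enumerate}
\item There are $a,b\ge1$ with $f^{2a}=f^a\circ g^b$ and $g^{2b}=g^b\circ f^a$.
\item $f$ and $g$ have the same preperiodic points in $X(k)$.
\item $\mu_f=\mu_g$.
\item $G_f-G_g$ is constant.
\item $G_f-G_g$ is constant near some classical point of $\J_f$.
\end{enumerate}
If $f$ and $g$ are polynomial maps of $\bA^N$ extending to endomorphisms of $\bP^N$, these are also equivalent to:
\begin{enumerate}
\item[(6)] $\J_f=\J_g$.
\end{enumerate}
\end{theorem}

The new implications are $(4)\Rightarrow(1)$ and $(5)\Rightarrow(4)$. The others are elementary or follow from theorems of Yuan--Zhang.

For $N=1$, condition \eqref{eq:star} says that $\J_f$ contains a classical point. It holds for polynomials without potential good reduction \cite[\S5]{GY26}, and more generally when the Lyapunov exponent is positive \cite{FRL25}. When the exponent vanishes, rigidity fails \cite[\S1]{JY26}.

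For a basic example in dimension $N$, take $f=P/t$ with $0<|t|<1$, where $P$ is a polynomial map with integral coefficients. Suppose that the reduction of $P$ has degree $d$, extends to $\bP^N$, and has $d^N$ simple zeros. The bounded orbits then form a Cantor set of classical points on which $f$ is \'etale, so \eqref{eq:star} holds.

For $N\ge2$, bad reduction cannot replace \eqref{eq:star}. If $p$ is a polynomial of degree $d$ and $0<|t|<1$, the maps $(p(x),y^d)$ and $(p(x),y^d+ty)$ have the same Green function but different preperiodic points.

\subsection{Local rigidity and finiteness of symmetries}
Over $\C$, Dujardin--Favre--Gauthier \cite{DFG23} and Ji--Xie \cite{JX23} proved that local holomorphic maps relating the equilibrium measures of two non-exceptional rational maps are algebraic. Local rigidity is also an ingredient of the proof of the dynamical Andr\'e--Oort conjecture \cite{JX26}. Our second theorem is a non-Archimedean statement of this type. We write $\equiv$ for equality of potentials up to an additive constant; see \S\ref{sec:green}.

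\begin{theorem}\label{thm:local}
Let $f$ and $g$ be polarized endomorphisms, of degrees $d$ and $e$, of smooth projective varieties $X$ and $Y$ of dimension $N$. Assume that $f$ satisfies \eqref{eq:star}. Let $\sigma$ be an analytic map from a neighborhood of a classical point of $\J_f$ to $Y^{\an}$ such that
\[
\sigma^*G_g\equiv c\,G_f\qquad\text{for some }c>0.
\]
Then the Zariski closure $Z\subset X\times Y$ of the graph of $\sigma$ has dimension $N$. Moreover, there are $a,b\ge1$ with $d^a=e^b$ such that $Z$ is preperiodic under $(f^a,g^b)$.
\end{theorem}

Harmonic functions on a disc are constant, so for $N=1$ the hypothesis amounts to proportionality of $\sigma^*\mu_g$ and $\mu_f$. Ji and Yap \cite{JY26} prove that case when $\sigma$ is assumed to be algebraic. The algebraicity of $\sigma$ appears to be new even for $N=1$.

Both theorems come from the following analogue of Levin's finiteness theorem \cite{Lev90}. Here $\bD$ is the open unit polydisc of dimension $N$. Potentials, semipositive metrics and the Monge--Amp\`ere operator $\MA$ are recalled in Section \ref{sec:prelim}.

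\begin{theorem}\label{thm:finite}
Let $u$ be a potential on $\bD$ such that $\MA(u)\ne0$ and classical points are dense in $\supp\MA(u)$. Let $G$ be a semipositive metric on a very ample line bundle over a smooth projective variety $Y$ of dimension $N$, and let $C\ge1$. Then only finitely many analytic maps $\sigma\colon\bD\to Y^{\an}$ satisfy $\sigma^*G\equiv cu$ for some $c\in[C^{-1},C]$.
\end{theorem}

It also yields a bound that is uniform in the degree. Let $\mathcal S_f$ be the semigroup of endomorphisms $w$ of $X$ such that $w^*L\simeq L^{e(w)}$ and $w^*G_f\equiv e(w)G_f$ for some $e(w)\ge1$. It contains every endomorphism polarized by $L$ whose equilibrium measure is $\mu_f$.

\begin{theorem}\label{thm:growth}
If $f$ has degree $d$ and satisfies \eqref{eq:star}, there is a constant $K$ such that for every $n\ge0$,
\[
\#\{w\in\mathcal S_f : d^n\le e(w)<d^{n+1}\}\le K .
\]
\end{theorem}

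\subsection{Strategy of the proof}
We follow the outline of Levin's argument. If $\varphi$ is an inverse branch of $f^n$ and $e^m$ is comparable to $d^n$, then $g^m\circ\sigma\circ\varphi$ is again a symmetry of the Green functions, with a bounded scaling constant. Finiteness of such symmetries forces relations. Two obstacles arise: bounded families of analytic maps are not compact over $k$, and in higher dimension the maps are not conformal and could collapse some directions.

\subsubsection{No small symmetries}
Since $|j|=1$ for every non-zero integer $j$, an automorphism of a polydisc that is close to the identity and moves a point carries a small ball around that point to infinitely many disjoint balls. If it nearly preserves $u$, these balls have nearly the same mass, so the point is not in $\supp\MA(u)$. The equality $|j|=1$ is also decisive in \cite{GY26}, where it enters through Newton's identities.

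We use this observation twice. First, if a sequence of symmetries collapsed a direction, the flow along that direction would nearly preserve $u$. So there is no collapse. The images of a small ball then have definite mass, and finiteness of the total mass replaces Montel's theorem. Second, two close terms of a convergent sequence differ by a small symmetry, and hence coincide.

\subsubsection{Inverse branches and algebraicity}
We construct inverse branches by a B\'ezout count, after Lyubich \cite{Lyu83} and Briend--Duval \cite{BD01}. Mixing shows that a positive proportion of them land in the domain of $\sigma$. A single symmetry $\tau$ is therefore equal to $g^m\sigma\varphi$ for about $d^{nN}$ branches $\varphi$. If an algebraic equation vanished to high order along the graph of $\tau$, its pullback would have more zeros on a certain curve than B\'ezout's theorem allows. This bounds orders of vanishing linearly in the degree, which is a classical criterion of algebraicity (compare \cite{Bos01}).

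\subsection{Further questions}
We do not obtain a uniform bound on common preperiodic points in higher dimension. The degeneration method of \cite{GY26,JY26} would also require an understanding of the limits that fail \eqref{eq:star}. The product example above suggests a question: if $\mu_f=\mu_g$ while $f$ and $g$ are unrelated, must they preserve a common foliation of positive rank along which the Green function is locally constant?

Theorem \ref{thm:finite} is false in residue characteristic $p$. The Julia set of $(z^p-z)/p$ is $\Z_p$, and all translations by $\Z_p$ preserve its Green function. It would be interesting to know whether $p$-adic group actions are the only obstruction in every dimension.

\section{Polydiscs, potentials and equilibrium measures}\label{sec:prelim}

\subsection{Polydiscs}
All radii belong to $|k^\times|$. We write $\bB(a,r)$ and $\bD(a,r)$ for the closed and open polydiscs in $\bA^{N,\an}$ with classical center $a$ and radius $r$. Put $\bB(r)=\bB(0,r)$, $\bB=\bB(1)$ and $\bD=\bD(0,1)$. The supremum norm on $\bB(r)$ is $\|\sum h_\alpha z^\alpha\|_r=\max|h_\alpha|r^{|\alpha|}$.

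We use the following standard facts \cite{BGR84}. Line bundles on a closed polydisc are trivial. A nowhere vanishing analytic function on a polydisc has constant absolute value. For analytic maps $\varphi,\psi$ with values in $\bB(r)$,
\begin{equation}\label{eq:lip}
\|h\circ\varphi-h\circ\psi\|\le r^{-1}\|h\|_r\,\|\varphi-\psi\|.
\end{equation}

\begin{lemma}\label{lem:near}
Let $\tau$ be an analytic map on $\bB(r)$ with $\|\tau-\id\|_r<r$. Then $\tau$ is an automorphism of $\bB(r)$, and it maps $\bD(a,\rho)$ onto $\bD(\tau(a),\rho)$ for $\rho\le r$. For every classical point $a$ and all $i\ne j$,
\[
|\tau^i(a)-\tau^j(a)|=|\tau(a)-a|.
\]
\end{lemma}

\begin{proof}
After rescaling, $\tau$ reduces to the identity, so it is an automorphism. By \eqref{eq:lip} for $\tau$ and $\tau^{-1}$, it is an isometry on classical points and maps open polydiscs as stated.

Put $\eta=\tau-\id$ and $\theta=\|\eta\|_r/r<1$. We have $|\tau^i(a)-a|\le|\eta(a)|$, and so $|\eta(\tau^i(a))-\eta(a)|\le\theta|\eta(a)|$. Summing over $0\le i<j$ gives $|\tau^j(a)-a-j\eta(a)|\le\theta|\eta(a)|$. Since $|j|=1$, we get $|\tau^j(a)-a|=|\eta(a)|$.
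\end{proof}

\begin{lemma}\label{lem:unif}
Let $v$ be a continuous function on a compact set $E\subset\bA^{M,\an}$, and let $\eps>0$. There is $\delta>0$ such that $|v\circ\varphi-v\circ\psi|\le\eps$ whenever $\varphi,\psi$ are analytic maps from a closed polydisc into $E$ with $\|\varphi-\psi\|\le\delta$.
\end{lemma}

\begin{proof}
The functions with this property for all $\eps$ form a closed subalgebra of $C(E)$. By \eqref{eq:lip} it contains $|P|$ for every polynomial $P$. Now apply the Stone--Weierstrass theorem.
\end{proof}

\begin{lemma}\label{lem:split}
Every finite \'etale cover $W\to\bD$ is trivial.
\end{lemma}

\begin{proof}
For a one-dimensional closed disc this is \cite[Theorem 6.3.2]{Ber93}, since all covers are tame. In general, let $\varphi$ be a germ of section at $0$. Fix $r<1$, and let $h$ be an analytic function on the affinoid $W_r$ above $\bB(r)$. Expand $h\circ\varphi=\sum P_m$ in homogeneous polynomials.

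The section extends along the disc cut out of $\bB(r)$ by any line through $0$. Hence $|P_m|\le\sup_{W_r}|h|$ at all classical points of $\bB(r)$, and the series converges on $\bB(r')$ for all $r'<r$. Thus every germ of section at $0$ extends to $\bD$.
\end{proof}

\subsection{The Monge--Amp\`ere operator}
Let $U$ be an open subset of the analytification of a smooth $N$-dimensional variety. A \emph{potential} on $U$ is a function that is locally a uniform limit of functions $c\log\max_i|h_i|+b$. Here $c>0$, $b\in\mathbb R$, and the $h_i$ are finitely many analytic functions without common zero. The pullback of a potential by an analytic map is a potential.

Chambert-Loir and Ducros attach a positive Radon measure $\MA(u)$ on $U$ to each potential $u$; see \cite[\S5.6, \S6]{CLD12} and \cite[\S8]{BE21}. It has the following properties.
\begin{enumerate}
\item[(M1)] It is compatible with restriction to open subsets and with isomorphisms.
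\item[(M2)] $\MA(cu+\log|h|+b)=c^N\MA(u)$ for $c>0$, $b\in\mathbb R$ and $h$ invertible. Constant functions have zero measure.
\item[(M3)] If $u_n\to u$ uniformly, then $\MA(u_n)\to\MA(u)$ weakly.
\end{enumerate}

\subsection{Green functions}\label{sec:green}
Replacing $L$ by a power only rescales Green functions, so we assume that $L$ is very ample. Let $\wh X\subset\bA^{M+1}\setminus\{0\}$ be the punctured cone over $X$. Sections of $L^m$ are functions on $\wh X$ that are homogeneous of degree $m$.

A \emph{semipositive metric} is a function $G$ on $\wh X^{\an}$ that is a uniform limit of functions $\frac1m\log\max_i|s_i|$, where the $s_i\in H^0(L^m)$ have no common zero. The difference of two such metrics is a continuous function on $X^{\an}$. In particular $G-\log\|\cdot\|$ is bounded. Composing $G$ with local sections of $\wh X\to X$ gives potentials, and their measures glue to a measure $\MA(G)$ on $X^{\an}$ of mass $(L^N)$.

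An analytic map $\sigma$ from a closed polydisc to $X^{\an}$ has a lift $\wh\sigma$ to the cone, and $G\circ\wh\sigma$ is well defined up to a constant. For a map $\sigma$ on an open polydisc, we write $\sigma^*G\equiv u$ if $G\circ\wh\sigma-u$ is constant on every closed sub-polydisc. For an endomorphism $w$, the notation $w^*G\equiv eG$ means that $G\circ\wh w-eG$ is constant for a lift $\wh w$ to the cone.

A polarized endomorphism $f$ of degree $d$ has a homogeneous lift $\wh f$. Its Green function is the semipositive metric
\[
G_f=\lim_{n\to\infty}d^{-n}\log\|\wh f^{\,n}\|,\qquad G_f\circ\wh f=d\,G_f,
\]
and $\mu_f=\MA(G_f)/(L^N)$. Changing the lift changes $G_f$ by a constant.

The map $f$ is finite and flat of degree $d^N$. For $h\in C(X^{\an})$, let $\Lambda h(y)$ be the average of $h$ over the geometric fiber of $f$ at $y$, counted with multiplicity. This is again a continuous function. Fix a finite map $\pi=[s_0:\dots:s_N]\colon X\to\bP^N$ given by sections of $L$ and \'etale above $[0:\dots:0:1]$. Let $\mu_0$ be the normalized pullback of the Dirac mass at the Gauss point. Then
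\begin{equation}\label{eq:limit}
\int h\,d\mu_f=\lim_{n\to\infty}\int\Lambda^nh\,d\mu_0 ;
\end{equation}
see \cite{CL06} and \cite[\S8]{BE21}. It follows that $\int h\cdot(h'\circ f)\,d\mu_f=\int\Lambda h\cdot h'\,d\mu_f$. In particular $\mu_f$ is invariant and $f^{-1}(\J_f)=\J_f$.

\begin{lemma}\label{lem:criterion}
Condition \eqref{eq:star} holds if $\J_f$ contains a classical point whose backward orbit is Zariski dense. It also holds if $\J_f$ contains a classical point at which all iterates of $f$ are \'etale.
\end{lemma}

\begin{proof}
The first statement follows from $f^{-1}(\J_f)=\J_f$. For the second, let $E$ be the Zariski closure of the classical points of $\J_f$. Since $f$ is open, $f^{-1}(E)=E$. So some iterate satisfies $f^{-m}(E_i)=E_i$ for every component $E_i$ of $E$. If $E\ne X$, then $f^m|_{E_i}$ has degree $d^{m\dim E_i}<d^{mN}$. Hence $f^m$ is ramified along all of $E$, a contradiction.
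\end{proof}

We will quote two known results.

\begin{theorem}\label{thm:YZ}\leavevmode
\begin{enumerate}
\item If $G,G'$ are semipositive metrics on $L$ and $\int(G-G')\,d(\MA(G)-\MA(G'))=0$, then $G-G'$ is constant.
\item If two polarized endomorphisms of $X$ have a Zariski dense set of common preperiodic points, then they have the same equilibrium measure.
\end{enumerate}
\end{theorem}

Part (1) is the equality case of the local Hodge index theorem \cite[Theorem 2.1]{YZ17}, in the form used to prove \cite[Corollary 2.2]{YZ17}. Part (2) is due to Yuan--Zhang \cite{YZ17,YZ13}; see also \cite[Corollary B]{Car20}.

\subsection{Mixing}
The next result is proved in \cite{FRL10} for $N=1$. We give a proof modeled on the complex one \cite{DS10}.

\begin{proposition}\label{prop:mixing}
For all Borel sets $E,E'\subset X^{\an}$, we have $\mu_f(E\cap f^{-n}E')\to\mu_f(E)\mu_f(E')$.
\end{proposition}

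\begin{proof}
Let $\mathcal P$ be the set of functions $\psi=\frac1m\log\max_i|t_i|-G_f$, where the $t_i\in H^0(L^m)$ have no common zero. Its span is dense in $C(X^{\an})$ by the lattice form of the Stone--Weierstrass theorem \cite[\S7]{Gub98}. We need two properties of $\mathcal P$.

\emph{First, $d\Lambda\psi\in\mathcal P$ for $\psi\in\mathcal P$.} The $t_i^d$ are sections of $f^*L^m$. Take indeterminates $T_i$ and form the norm of $\sum T_it_i^d$ under $f$. Its coefficients are sections of $L^{md^N}$ without common zero, and they define some $\psi'\in\mathcal P$. Gauss's lemma gives $md\cdot d^N\Lambda\psi=md^N\psi'$.

\emph{Second, there is $C$ with $\sup\psi\le\int\psi\,d\mu_0+C$ for all $\psi\in\mathcal P$.} For a non-zero $t\in H^0(L^m)$, put $\|t\|=|t|/\max_j|s_j|^m$. Let $\xi_1,\dots,\xi_q$ be the points above the Gauss point. It is enough to prove that
\[
\sup\log\|t\|\le\min_j\log\|t\|(\xi_j)+Cm .
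\]
The coefficients of the characteristic polynomial of $t$ relative to $\pi$ are homogeneous polynomials, and their norms are maximal at the Gauss point. So $\|t\|$ attains its supremum at some $\xi_j$. For $X=\bP^N$ and $\pi=\id$, this finishes the proof of the inequality.

In general we must compare the $\xi_j$. Consider the line through $[0:\dots:0:1]$ parametrized by the Gauss point of $\bP^{N-1}$. It is defined over the completed residue field of that point, and it contains the Gauss point of $\bP^N$. By Bertini's theorem its preimage under $\pi$ is a smooth, geometrically connected curve. This curve contains the $\xi_j$, and $t$ does not vanish identically on it. By the Poincar\'e--Lelong formula \cite{Thu05}, the Laplacian of $\log\|t\|$ on the curve has total variation at most $2m(L^N)$. Its slopes are bounded by the same number. The $\xi_j$ are joined by paths of finite length that do not depend on $t$, so the inequality follows.

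Now let $\psi\in\mathcal P$. The two properties and \eqref{eq:limit} give
\[
\sup\Lambda^n\psi\le\int\Lambda^n\psi\,d\mu_0+Cd^{-n}\longrightarrow\int\psi\,d\mu_f .
\]
Since $\int\Lambda^n\psi\,d\mu_f=\int\psi\,d\mu_f$, we get $\Lambda^n\psi\to\int\psi\,d\mu_f$ in $L^1(\mu_f)$. By density this holds for every continuous function. As $\mu_f$ is a Radon measure, the proposition follows by approximating indicator functions in $L^2(\mu_f)$.
\end{proof}

\section{Finiteness of local symmetries}
In this section $u$ is a potential on $\bD$, $\nu=\MA(u)$, and $A$ is the set of classical points of $\supp\nu$. We assume that $A$ is non-empty and dense in $\supp\nu$. These assumptions are inherited by every open polydisc centered at a point of $A$.

\subsection{Maps close to the identity}

\begin{proposition}\label{prop:small}
Let $r<1$, and let $\tau_n$ be analytic maps on $\bB(r)$ with $\|\tau_n-\id\|_r<r$. Suppose that $u\circ\tau_n\to u$ uniformly on $\bB(r)$. Then $\tau_n(a)\to a$ for every $a\in A\cap\bB(r)$.
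\end{proposition}

\begin{proof}
Otherwise, after extraction, $|\tau_n(a)-a|\ge\rho$ for some radius $\rho$. Put $U=\bD(a,\rho)$, so that $\nu(U)>0$. By Lemma \ref{lem:near}, for each $n$ the sets $\tau_n^j(U)$, $j\ge0$, are pairwise disjoint subsets of $\bB(r)$.

For fixed $j$ we have $u\circ\tau_n^j\to u$ uniformly. By (M1) and (M3),
\[
\liminf_n\nu(\tau_n^jU)=\liminf_n\MA(u\circ\tau_n^j)(U)\ge\nu(U).
\]
Summing over $j<J$ gives $\nu(\bB(r))\ge J\nu(U)$ for every $J$. This is impossible, since $\bB(r)$ is compact.
\end{proof}

\subsection{Classical points determine analytic functions}

\begin{lemma}\label{lem:dense}
An analytic function on $\bD$ that vanishes on $A$ is zero.
\end{lemma}

\begin{proof}
Suppose that $h\ne0$ vanishes on $A$. Choose $a\in A$ where its order of vanishing $m$ is minimal. Some partial derivative $h_1$ of $h$, of order $m-1$, has non-zero differential at $a$. It vanishes on $A$, and hence on $\supp\nu$.

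Take $h_1$ as the first coordinate near $a$, shrink, and rescale. We may then assume that $u$ is continuous on $\bB$ and that $\nu\ne0$ is carried by $H=\{z_1=0\}$.

Let $\lambda_t(z)=(tz_1,z_2,\dots,z_N)$. For $0<|t|\le1$ this is an open immersion of $\bD$ into itself, and it is the identity on $H$. So $\MA(u\circ\lambda_t)=\nu$. Letting $t\to0$, Lemma \ref{lem:unif} and (M3) give $\nu=\MA(u\circ\lambda_0)$. The function $u\circ\lambda_0$ is invariant under translations of $z_1$, so $\nu$ is too. This contradicts the fact that $\nu\neq0$ is carried by $H$.
\end{proof}

\begin{lemma}\label{lem:test}
There is a countable set $A_0\subset A$ with the following property. Let $h_n$ be power series with uniformly bounded coefficients such that $h_n(a)\to0$ for all $a\in A_0$. Then $\|h_n\|_r\to0$ for every $r<1$.
\end{lemma}

\begin{proof}
Let $c_0$ be the Banach space of families $(x_\alpha)_{\alpha\in\mathbb N^N}$ in $k$ that tend to $0$. Its dual is the space of power series with bounded coefficients, and evaluation at a classical point $a\in\bD$ corresponds to the vector $(a^\alpha)_\alpha\in c_0$.

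Let $V$ be the closed span of these vectors for $a\in A$. The quotient $c_0/V$ is a Banach space of countable type. If it were non-zero, it would carry a non-zero continuous linear form \cite[Theorem 3.16]{vR78}, contradicting Lemma \ref{lem:dense}. So $V=c_0$.

Every standard basis vector is therefore a limit of finite combinations of evaluation vectors. Let $A_0$ consist of the countably many points involved. Each coefficient of $h_n$ then tends to $0$, and boundedness gives $\|h_n\|_r\to0$ for $r<1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}
Suppose that $\sigma_n$ are pairwise distinct maps with $\sigma_n^*G\equiv c_nu$ and $c_n\in[C^{-1},C]$. We may assume that $0\in A$. We pass to subsequences freely. By the identity theorem, the maps remain distinct on any smaller polydisc.

\medskip
\noindent\emph{Step 1. The sequence is bounded.}
On a fixed closed polydisc around $0$, choose lifts $\wh\sigma_n$ to the cone with $\|\wh\sigma_n(0)\|=1$. The functions $u$ and $G-\log\|\cdot\|$ are bounded, and $G\circ\wh\sigma_n-c_nu$ is constant. So $\|\wh\sigma_n\|$ is bounded independently of $n$.

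We may assume that the zeroth coordinate of $\wh\sigma_n(0)$ has absolute value $1$. By \eqref{eq:lip}, we have $\|\wh\sigma_n-\wh\sigma_n(0)\|<1$ on a smaller polydisc independent of $n$. Rescale that polydisc to $\bB$ and divide by the zeroth coordinate. Now $\sigma_n=(\sigma_{n,1},\dots,\sigma_{n,M})$ maps $\bB$ into the compact set
\[
Y_0=Y^{\an}\cap\{|z_1|\le1,\dots,|z_M|\le1\}\subset\bA^{M,\an}.
\]
With $v=G(1,\cdot)$, there are constants $b_n$ such that
\begin{equation}\label{eq:pot}
v\circ\sigma_n=c_nu+b_n .
\end{equation}

\medskip
\noindent\emph{Step 2. No direction collapses.}
All minors of the Jacobian matrix $D\sigma_n$ have norm at most $1$ on $\bB$. Call a size $\ell$ \emph{degenerate} if all $\ell\times\ell$ minors tend to $0$ uniformly on every $\bB(r)$, $r<1$. The empty minor is $1$, so $0$ is not degenerate. Let $\ell\le N$ be the largest non-degenerate size.

By Lemma \ref{lem:test}, after extraction and renumbering of the coordinates, there are $a\in A$ and $\eps\in(0,1]$ such that
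\[
\Delta_n=\det\frac{\partial(\sigma_{n,1},\dots,\sigma_{n,\ell})}{\partial(z_1,\dots,z_\ell)}\qquad\text{satisfies}\qquad|\Delta_n(a)|\ge\eps .
\]
We claim that $\ell=N$. Suppose that $\ell<N$, and define a derivation by
\[
\xi_n(h)=\det\frac{\partial(\sigma_{n,1},\dots,\sigma_{n,\ell},h)}{\partial(z_1,\dots,z_{\ell+1})}.
\]
Its coefficients have norm at most $1$, and $\xi_n(z_{\ell+1})=\Delta_n$. Each $\xi_n(\sigma_{n,i})$ is zero or a minor of the degenerate size $\ell+1$.

Fix $r$ with $|a|<r<1$ and $t\in k$ with $0<|t|<\eps r$. On analytic functions on $\bB(r)$, the operator $t\xi_n$ has norm at most $|t|/r<1$. Since $|j!|=1$, the series $\exp(t\xi_n)$ converges. It defines an automorphism $\tau_n$ of $\bB(r)$ with
\[
\|h\circ\tau_n-h-t\,\xi_n(h)\|_r\le |t|^2r^{-1}\|\xi_n(h)\|_r .
\]
Applying this to the coordinates gives $\|\tau_n-\id\|_r\le|t|<r$ and $|\tau_n(a)-a|\ge\eps|t|$. Applying it to the $\sigma_{n,i}$ gives $\|\sigma_n\circ\tau_n-\sigma_n\|_r\to0$. By Lemma \ref{lem:unif} and \eqref{eq:pot}, $u\circ\tau_n\to u$ uniformly on $\bB(r)$. This contradicts Proposition \ref{prop:small}, and so $\ell=N$.

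\medskip
\noindent\emph{Step 3. A subsequence converges.}
Let $p$ be the projection to the first $N$ coordinates, and put $T_n=D(p\circ\sigma_n)(a)$. Then $\|T_n^{-1}\|\le\eps^{-1}$. Fix $r<\eps$. The map
\[
z\longmapsto T_n^{-1}\bigl(p\sigma_n(a+z)-p\sigma_n(a)\bigr)
\]
differs from the identity on $\bB(r)$ by at most $r^2/\eps<r$. By Lemma \ref{lem:near}, $p\circ\sigma_n$ is an open immersion on $U=\bD(a,r)$.

Thus $\sigma_n|_U$ is a closed immersion into the open subset $p^{-1}(p\sigma_nU)$ of $Y^{\an}$. Both spaces are smooth of dimension $N$, so $\sigma_n|_U$ is an open immersion into $Y^{\an}$.

Let $a'\in A\cap U$ and $\rho\le r$. The set $\sigma_n(\bD(a',\rho))$ lies in the open polydisc of radius $\rho$ around $\sigma_n(a')$ in $\bA^{M,\an}$. By (M1) and (M2), its mass for $\MA(G)$ is
\[
c_n^N\,\nu(\bD(a',\rho))\ge C^{-N}\nu(\bD(a',\rho))>0 .
\]
Open polydiscs of radius $\rho$ are equal or disjoint, and $\MA(G)$ has finite mass. So finitely many of them contain all the points $\sigma_n(a')$. As $\rho$ is arbitrary, the sequence $\sigma_n(a')$ is totally bounded in $k^M$.

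Apply Lemma \ref{lem:test} to $U$. By a diagonal extraction, $\sigma_n$ converges at every point of the resulting countable set. The same lemma, applied to differences, shows that $\sigma_n$ is uniformly Cauchy on closed sub-polydiscs of $U$. Let $\sigma_\infty\colon U\to Y^{\an}$ be the limit.

\medskip
\noindent\emph{Step 4. Conclusion.}
We have $|\det D(p\circ\sigma_\infty)(a)|\ge\eps$, so $\sigma_\infty$ is a local isomorphism at $a$. For a sufficiently small radius $r'$ and large $n$, the map $\theta_n=\sigma_\infty^{-1}\circ\sigma_n$ is defined on $\bB(a,r')$, and it converges uniformly to the identity.

Take large $m\ne n$ and put $\tau=\theta_m^{-1}\circ\theta_n$. This is an automorphism of $\bB(a,r')$ with $\|\tau-\id\|<r'$ and $\sigma_m\circ\tau=\sigma_n$. By \eqref{eq:pot},
\[
c_m\,u\circ\tau+b_m=c_nu+b_n .
\]
The functions $u$ and $u\circ\tau$ have the same maximum and the same minimum on $\bB(a,r')$. They are not constant there, because $a\in\supp\nu$. Hence $c_m=c_n$, $b_m=b_n$, and $u\circ\tau=u$.

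Proposition \ref{prop:small}, applied to the constant sequence $\tau$, shows that $\tau$ fixes $A\cap\bD(a,r')$ pointwise. By Lemma \ref{lem:dense}, $\tau=\id$. So $\sigma_m=\sigma_n$, a contradiction.\qed

\section{Inverse branches}
Let $f$ be polarized by $L$, of degree $d$, and write $\mu=\mu_f$.

A \emph{ball} is an open set $B\subset X^{\an}$ that is mapped isomorphically onto an open polydisc in $\{s_0\ne0\}$ by some finite map $\pi=[s_0:\dots:s_N]$ given by sections of $L$. The balls centered at a classical point form a basis of its neighborhoods. We identify $B$ with $\bD$ by an affine change of the coordinates $s_i/s_0$. We regard $G_f$ as a potential on $B$ through the lift $s_0=1$.

An \emph{inverse branch} of $f^n$ on $B$ is an analytic map $\varphi\colon B\to X^{\an}$ with $f^n\circ\varphi=\id$. It is an isomorphism onto a connected component of $f^{-n}(B)$, so distinct branches have disjoint images. By the functional equation, (M1) and (M2),
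\begin{equation}\label{eq:branch}
\varphi^*G_f\equiv d^{-n}G_f,\qquad \mu(\varphi(E))=d^{-nN}\mu(E)\quad\text{for Borel sets }E\subset B .
\end{equation}

\subsection{Counting branches}
Let $\ell\subset\bP^N$ be a line through the center of $\pi(B)$. The curve $\Gamma_n=(\pi\circ f^n)^{-1}(\ell)$ is an intersection of $N-1$ divisors in $|L^{d^n}|$, so its degree is at most $(L^N)d^{n(N-1)}$. It is smooth along the discs $\varphi(\ell\cap B)$, where $\varphi$ runs over the inverse branches. Apply B\'ezout's theorem to the components on which a section $s\in H^0(L^D)$ does not vanish identically. Counting with multiplicity, we obtain
\begin{equation}\label{eq:bezout}
\sum_{\varphi}\#\{\text{isolated zeros of }\varphi^*s\text{ on }\ell\cap B\}\le D\,(L^N)\,d^{n(N-1)} .
\end{equation}

\begin{lemma}\label{lem:hit}
Let $H$ be the divisor of a non-zero section $s\in H^0(L^D)$. At most $D(L^N)d^{n(N-1)}$ inverse branches of $f^n$ on $B$ have an image that meets $H$.
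\end{lemma}

\begin{proof}
Choose $r<1$ so that $\varphi^*s$ has a zero in $\bB(r)$ for each of the finitely many branches in question. Rescale $\bB(r)$ to the unit polydisc, trivialize, and normalize each $\varphi^*s$ to have norm $1$. These functions are not units, so their reductions are non-constant polynomials.

Choose a line $\ell$ through the center whose reduced direction is not a zero of any of their top-degree forms. Each $\varphi^*s$ restricts to a non-zero function with a zero on $\ell\cap\bB(r)$. Now apply \eqref{eq:bezout}.
\end{proof}

\begin{proposition}\label{prop:many}
For every $\eps>0$ there is a proper Zariski closed set $V_\eps\subset X$ with the following property. On any ball disjoint from $V_\eps$, every iterate $f^n$ has at least $(1-\eps)d^{nN}$ inverse branches.
\end{proposition}

\begin{proof}
Let $V$ be the divisor of a section of some $L^D$ that contains the critical values of $f$. Put $V_\eps=V\cup f(V)\cup\dots\cup f^{j-1}(V)$, with $j$ to be chosen. Let $p_nd^{nN}$ be the number of branches of $f^n$ on a ball disjoint from $V_\eps$.

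By Lemma \ref{lem:split}, $p_n=1$ for $n\le j$. By the same lemma, a branch of $f^n$ whose image avoids $V$ gives rise to $d^N$ branches of $f^{n+1}$. Lemma \ref{lem:hit} then gives $p_{n+1}\ge p_n-D(L^N)d^{-n}$. So $p_n\ge1-2D(L^N)d^{-j}$ for all $n$, and we take $j$ large.
\end{proof}

\subsection{Branches landing in a given open set}

\begin{proposition}\label{prop:land}
Assume \eqref{eq:star}, and let $U\subset X^{\an}$ be an open set with $\mu(U)>0$. There are $\eps>0$ and a ball $B$, centered at a classical point of $\J_f$, such that for all large $n$ at least $\eps d^{nN}$ inverse branches of $f^n$ on $B$ have their image in $U$.

In particular, classical points are dense in $\J_f$.
\end{proposition}

\begin{proof}
Since $\mu$ is a Radon measure, we may shrink $U$ to a basic open set of positive measure. So $U$ is defined, in an affine open set $W\subset X$, by finitely many strict inequalities on the absolute values of non-zero regular functions $R_i$. Let $H$ be the divisor of a section of a power of $L$ that contains $X\setminus W$ and the zeros of the $R_i$.

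If the image of a branch $\varphi$ avoids $H$, then each $R_i\circ\varphi$ is invertible on a polydisc and has constant absolute value. The image is then either contained in $U$ or disjoint from it.

Put $\eps=\mu(U)/4$. By \eqref{eq:star}, there is a classical point $y\in\J_f\setminus V_\eps$. Let $B$ be a ball centered at $y$ and disjoint from $V_\eps$. Then $\mu(B)>0$, and Proposition \ref{prop:mixing} gives
\[
\mu(U\cap f^{-n}B)\ge3\eps\mu(B)\qquad\text{for large }n.
\]
By \eqref{eq:branch} and invariance, the part of $f^{-n}B$ not covered by branches has mass at most $\eps\mu(B)$. By Lemma \ref{lem:hit}, the branches that meet $H$ have total mass $O(d^{-n})$. So for large $n$, the branches contained in $U$ have total mass at least $\eps\mu(B)$. Each has mass $d^{-nN}\mu(B)$, which proves the count.

For any such branch, $\varphi(y)$ is a classical point of $\J_f\cap U$. This proves the last statement.
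\end{proof}

Under \eqref{eq:star}, Theorem \ref{thm:finite} therefore applies to the potential $G_f$ on every ball that meets $\J_f$.

\section{Non-Archimedean rigidity}

\subsection{Proof of Theorem \ref{thm:local}}
Let $x$ be the given classical point of $\J_f$. Choose a ball centered at $x$, small enough that its coordinates, the map $\sigma$ and the relation $\sigma^*G_g\equiv cG_f$ extend to the closed polydisc $\bB$. Fix a radius $\rho<1$, and let $U=\bD(0,\rho)$ in these coordinates. Apply Proposition \ref{prop:land} to $U$. We obtain a ball $B$ centered at a classical point $y\in\J_f$.

\medskip
\noindent\emph{Step 1. One symmetry occurs many times.}
For large $n$, define $m=m(n)\ge0$ by $1\le ce^md^{-n}<e$. If $\varphi$ is a branch of $f^n$ on $B$ with image in $U$, then
\[
(g^m\circ\sigma\circ\varphi)^*G_g\equiv c\,e^md^{-n}\,G_f\qquad\text{on }B .
\]
By Theorem \ref{thm:finite}, these maps belong to a finite set. So there are a map $\tau\colon B\to Y^{\an}$, a constant $\kappa>0$, and an infinite set $I$ of integers such that, for each $n\in I$, at least $\kappa d^{nN}$ of these branches satisfy
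\begin{equation}\label{eq:tau}
g^{m(n)}\circ\sigma\circ\varphi=\tau .
\end{equation}
Let $Z'$ be the Zariski closure of the graph of $\tau$. By the identity theorem, $Z$ and $Z'$ are irreducible, and the graph of $\sigma$ over $\varphi(B)$ is Zariski dense in $Z$. Hence
\begin{equation}\label{eq:image}
(f^n,g^{m(n)})(Z)=Z'\qquad\text{for }n\in I .
\end{equation}

\medskip
\noindent\emph{Step 2. A bound on orders of vanishing.}
Let $P$ be a form of bidegree $(\delta,\delta)$ on $\wh X\times\wh Y$, with $\delta\ge1$, that does not vanish on $Z'$. Let $T$ be the order of vanishing of $P(z,\tau(z))$ at $y$. We show that $T\le C_1\delta$, with $C_1$ independent of $P$ and $\delta$.

The expression $\|P\|=|P|\exp(-\delta G_f-\delta G_g)$ defines a continuous function on $(X\times Y)^{\an}$. Let $A_P$ be its maximum. Fix lifts $\wh\iota$ and $\wh\sigma$ of the inclusion and of $\sigma$ on $\bB$. For $n\in I$, put
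\[
h_n=P\bigl(\wh f^{\,n}\circ\wh\iota,\ \wh g^{\,m(n)}\circ\wh\sigma\bigr).
\]
This is an analytic function on $\bB$. The functions $G_f\circ\wh\iota$ and $G_g\circ\wh\sigma$ are bounded, and $e^{m(n)}=O(d^n)$. So there is $C_0>0$, independent of $P$, $\delta$ and $n$, such that on $\bB$
\begin{equation}\label{eq:size}
\exp(-C_0\delta d^n)\,\|P\|(f^n,g^{m(n)}\sigma)\le|h_n|\le A_P\exp(C_0\delta d^n).
\end{equation}

Choose a line $\ell$ through $y$ on which $P(z,\tau(z))$ is not identically zero. Let $\Delta\subset\ell\cap B$ be a closed disc centered at $y$, and let $a_P>0$ be the maximum of $\|P\|(z,\tau(z))$ on $\Delta$. For a branch $\varphi$ satisfying \eqref{eq:tau}, the function $h_n\circ\varphi$ has at least $T$ zeros on $\Delta$, counted with multiplicity. By \eqref{eq:size}, its supremum on $\Delta$ is at least $a_P\exp(-C_0\delta d^n)$.

Let $Q_n$ be the Taylor polynomial of $h_n$ at $x$ of degree
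\[
D_n=\bigl\lceil 3C_0\delta d^n/\log(1/\rho)\bigr\rceil .
\]
On $U$ we have
\[
|h_n-Q_n|\le A_P\exp(C_0\delta d^n)\rho^{D_n}\le A_P\exp(-2C_0\delta d^n).
\]
For large $n\in I$, this is smaller than the supremum of $|h_n\circ\varphi|$ on $\Delta$. So $Q_n\circ\varphi$ is not identically zero on $\Delta$, and it has the same Weierstrass degree there as $h_n\circ\varphi$. It therefore has at least $T$ zeros on $\Delta$.

By the definition of a ball, $Q_n$ is the local expression of a section of $L^{D_n}$. Inequality \eqref{eq:bezout} gives
\[
T\kappa d^{nN}\le D_n(L^N)d^{n(N-1)} .
\]
Letting $n\to\infty$ in $I$, we get $T\le C_1\delta$ with $C_1=3C_0(L^N)/(\kappa\log(1/\rho))$.

\medskip
\noindent\emph{Step 3. Conclusion.}
By Step 2, the restriction to $Z'$ of a form of bidegree $(\delta,\delta)$ is determined by the jet of order $\lfloor C_1\delta\rfloor$ of $P(z,\tau(z))$ at $y$. So the Hilbert function of $Z'$ is $O(\delta^N)$, and $\dim Z'\le N$. Since $Z'$ dominates $X$, we have $\dim Z'=N$. The map in \eqref{eq:image} is finite, so $\dim Z=N$.

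The potential $G_f$ is not constant on $B$, so $\tau$ determines the number $ce^{m(n)}d^{-n}$. Take $n<n'$ in $I$, and put $a=n'-n$ and $b=m(n')-m(n)$. Then $d^a=e^b$, and \eqref{eq:image} gives $(f^a,g^b)(Z')=Z'$. For large $j$,
\[
(f^a,g^b)^j(Z)=\bigl(f^{aj-n},g^{bj-m(n)}\bigr)(Z').
\]
The right-hand side is invariant under $(f^a,g^b)$, because the two product maps commute. Thus $Z$ is preperiodic.\qed

\subsection{Proof of Theorem \ref{thm:growth}}
By \eqref{eq:star} and Proposition \ref{prop:many}, there is a ball $B$, centered at a classical point of $\J_f$, on which every $f^n$ has an inverse branch $\varphi_n$. If $w\in\mathcal S_f$ and $d^n\le e(w)<d^{n+1}$, then
\[
(w\circ\varphi_n)^*G_f\equiv e(w)d^{-n}\,G_f,\qquad 1\le e(w)d^{-n}<d .
\]
By Theorem \ref{thm:finite}, the map $w\circ\varphi_n$ lies in a finite set that does not depend on $n$. It determines $w$, since $\varphi_n(B)$ is Zariski dense in $X$.\qed

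\subsection{Proof of Theorem \ref{thm:global}}
Let $d$ and $e$ be the degrees of $f$ and $g$.

\smallskip
$(1)\Rightarrow(2)$. By induction, $f^a\circ g^{bn}=f^{a(n+1)}$ for all $n$. Since $f^a$ has finite fibers, a point has a finite orbit under $g^b$ if and only if it has a finite orbit under $f^a$.

\smallskip
$(2)\Rightarrow(3)\Rightarrow(4)$. Preperiodic points are Zariski dense \cite{Fak03}. Apply Theorem \ref{thm:YZ}(2), and then Theorem \ref{thm:YZ}(1).

\smallskip
$(4)\Rightarrow(1)$. Both maps lie in $\mathcal S_f$. For each $j\ge0$ with $e^j\le d^n$, there is $i\ge0$ with $d^n\le d^ie^j<d^{n+1}$. For large $n$, Theorem \ref{thm:growth} shows that two of the corresponding maps coincide:
\[
f^i\circ g^j=f^{i'}\circ g^{j'},\qquad j<j' .
\]
Since $g$ is surjective, we may cancel $g^j$. We obtain $f^{p+q}=f^p\circ g^r$ with $p\ge0$, $q,r\ge1$ and $d^q=e^r$. By induction $f^{p+tq}=f^p\circ g^{tr}$ for all $t\ge1$. Hence $f^{2tq}=f^{tq}\circ g^{tr}$ for all large $t$.

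By (4) we have $\J_g=\J_f$, so $g$ also satisfies \eqref{eq:star}. Exchanging the roles of the maps gives $q',r'\ge1$ with $d^{q'}=e^{r'}$ and $g^{2t'r'}=g^{t'r'}\circ f^{t'q'}$ for all large $t'$. Choose large $t,t'$ with $tq=t'q'$, and put $a=tq$ and $b=tr=t'r'$.

\smallskip
$(4)\Leftrightarrow(5)$. One direction is clear. Assume (5), and apply Theorem \ref{thm:local} to $\sigma=\id$. The diagonal is preperiodic under some $(f^a,g^b)$ with $d^a=e^b=:D$. So there are $j<j'$ such that the finite maps $p_j=(f^{aj},g^{bj})$ and $p_{j'}$ from $X$ to $X\times X$ have the same image. Let $W$ be the normalization of this image. Both maps lift to finite surjections $X\to W$.

Let $\mathcal N$ be the pullback of $L\boxtimes L^{-1}$ to $W$. Since $p_j^*\mathcal N$ is trivial, taking norms shows that $\mathcal N$ is torsion. Through a trivialization of a power of $\mathcal N$, the difference of $G_f$ on the first factor and $G_g$ on the second becomes a continuous function $\Phi$ on $W^{\an}$. Up to additive constants,
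\[
\Phi\circ p_j=D^j(G_f-G_g),\qquad \Phi\circ p_{j'}=D^{j'}(G_f-G_g).
\]
Both functions have the same oscillation as $\Phi$. Since $D^j\ne D^{j'}$, the oscillation of $G_f-G_g$ is zero.

\smallskip
$(3)\Leftrightarrow(6)$ for polynomial maps. Again one direction is clear. Choose the lift of $f$ whose zeroth coordinate is $z_0^d$. On $\bA^{N,\an}$, the function $G_f$ is then non-negative and proper, and $G_f\circ f=d\,G_f$.

Take $\pi=\id$ in \eqref{eq:limit}. The $n$-th preimages of the Gauss point lie in the compact set $\{G_f\le Cd^{-n}\}$, for a constant $C$. So $\J_f\subset\{G_f=0\}$, and likewise $\J_g\subset\{G_g=0\}$. If $\J_f=\J_g$, then $G_f-G_g$ vanishes on the supports of both measures. By Theorem \ref{thm:YZ}(1) it is constant, and so $\mu_f=\mu_g$.\qed

\end{document}
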